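\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\newcommand{\gw}{\omega}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\IP}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The cone conjecture for pluriclosed flow beyond K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that pluriclosed flow can be continued inside the positive Aeppli cone as long as the torsion of a background metric satisfies a growth condition. The condition is vacuous for K\"ahler backgrounds, so this extends a recent theorem of Streets. As a consequence, the maximal existence conjecture holds on every compact complex surface whose minimal model is not of class VII with $b_2>0$, and on large classes of torus bundles in all dimensions.
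\end{abstract}

\maketitle

\section{Introduction}
\subsection{The cone conjecture on non-K\"ahler backgrounds}

The pluriclosed flow of Streets and Tian \cite{ST10} extends K\"ahler--Ricci flow to Hermitian metrics with $\del\delb\gw=0$. It moves the Aeppli class of the metric along the line $[\gw_0]-tc_1(M)$. If $\cP\subset H^{1,1}_A(M,\mathbb R)$ denotes the open convex cone of classes of pluriclosed metrics, no smooth solution can survive past
\[
\tau^*=\sup\{t>0\mid [\gw_0]-tc_1(M)\in\cP\}.
\]
The cone conjecture \cite[Conjecture 5.2]{ST13} asserts that the solution always survives until $\tau^*$. It was first verified on backgrounds with special curvature or fibration structure \cite{S16,GJS,SW,FSV}, where $\tau^*=\infty$. Very recently Streets \cite[Theorem 1.1]{S26} proved it on all compact K\"ahler manifolds. Our main result extends his theorem.

\begin{thm}\label{t:main}
Let $M$ be a compact connected complex manifold of one of the following types:
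\begin{enumerate}
\item a K\"ahler manifold;
\item a complex surface whose minimal model is not of class VII with $b_2>0$;
\item a holomorphic principal torus bundle over a K\"ahler manifold $B$, such that some K\"ahler class of $B$ pulls back to $-a\,c_1(M)\in H^2(M,\mathbb R)$ with $a\geq0$, or such that $B$ has a K\"ahler metric of nonpositive holomorphic bisectional curvature.
\end{enumerate}
Then for every pluriclosed metric $\gw_0$ on $M$, the pluriclosed flow starting at $\gw_0$ is smooth on $[0,\tau^*)$.
\end{thm}

\noindent Case (1) is the theorem of \cite{S26}. All three cases follow from one criterion, which holds on any compact complex manifold.

\begin{thm}\label{t:criterion}
Let $g_t$ be a pluriclosed flow on $M\times[0,\tau)$, with $M$ compact and $\tau<\infty$. Suppose that $[\gw_0]-\tau c_1(M)$ contains a pluriclosed metric $h$ such that
\begin{equation}\label{f:hyp}
|\del\gw_h|^2_{g_t}\leq C(1+\tr_{g_t}h)\qquad\text{on }M\times[0,\tau).
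\end{equation}
Then the flow extends smoothly past $\tau$.
\end{thm}

As in \cite{S16,S26}, we describe the flow by a $(1,0)$-form $\beta$ and a function $f$, and the task is to bound $f$ from above. In \cite{S26} this rests on an elliptic Gaussian estimate and Moser iteration, which use a K\"ahler background and uniform bounds for $\beta$ and $\del\beta$. When the background has torsion the equation for $\beta$ has a source term, and the maximum principle no longer gives these bounds.

We estimate $\del_tf$ pointwise instead. Its troublesome part is the divergence of $\beta$. We insert a large multiple of $\beta$ into the weighted scalar curvature of the flow, and find that the result is a supersolution of the heat equation up to a torsion term (Proposition \ref{p:scalar}). This bounds the divergence of $\beta$ by a \emph{small} multiple of the time derivative of a logarithmic volume density, which the potential itself controls. Hypothesis (\ref{f:hyp}) makes the torsion term small enough for Gr\"onwall's inequality. On a K\"ahler background that term vanishes, and our estimates use only the maximum principle.

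Two earlier ideas lie behind this. One is Streets' monotonicity for scalar curvature weighted by a dilaton or a one-form \cite[\S2]{S23}. Proposition \ref{p:scalar} is a variant of it, adapted to the equation satisfied by $\beta$. The other is the bound of Bamler and Zhang \cite[Lemma 3.1]{BZ} for the Laplacian of a heat solution along Ricci flow in terms of scalar curvature.

\subsection{Complex surfaces}

Surfaces are a principal motivation for the conjecture \cite{ST13,S20}. Among non-K\"ahler surfaces it was known for minimal surfaces of nonnegative Kodaira dimension and standard Hopf surfaces \cite{GJS}, and for the Inoue surfaces treated in \cite{SW,FSV}. On diagonal Hopf surfaces it was also known for symmetric initial data \cite{SU}.

Theorem \ref{t:main}(2) covers all Hopf, Inoue, Kodaira and properly elliptic surfaces, and all their iterated blow-ups, with arbitrary initial data. To our knowledge it is new for non-standard Hopf surfaces and for all the non-minimal non-K\"ahler surfaces on this list. On the latter $\tau^*$ is finite, so the flow does become singular, and it does so exactly at the predicted time.

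We do not settle the case of a minimal model of class VII with $b_2>0$. There we reduce the conjecture to a bound on the volume form, in place of the bound on the whole metric required in \cite{S16}.

\begin{cor}\label{c:volume}
Let $\gw_t$ be a pluriclosed flow on any compact complex surface, defined on $[0,\tau)$ with $\tau<\tau^*$. If $\gw_t^2\geq c\,\gw_0^2$ for some $c>0$, then the flow extends smoothly past $\tau$.
\end{cor}

\subsection{Torus bundles and foliations}

Theorem \ref{t:main}(3) is a special case of the following result.

\begin{thm}\label{t:foliation}
Let $\mathbb C^r$ act holomorphically and locally freely on a compact connected complex manifold $M$, with relatively compact image in $\mathrm{Aut}(M)$. Let $\gw^T$ be a closed semipositive $(1,1)$-form whose kernel is the tangent space to the orbits. Assume that either
\begin{enumerate}
\item[(i)] $[\gw^T]=-a\,c_1(M)$ in $H^2(M,\mathbb R)$ for some $a\geq 0$, or
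\item[(ii)] the transverse K\"ahler metric $\gw^T$ has nonpositive holomorphic bisectional curvature.
\end{enumerate}
Then $\tau^*=\infty$, and the pluriclosed flow exists for all time, for every initial pluriclosed metric.
\end{thm}

\noindent Case (i) involves no curvature assumption. It applies to principal torus bundles over K\"ahler manifolds whenever $c_1(B)<0$ or $b_2(M)=0$. It also applies to products of two compact Sasakian manifolds, regular or not. Case (ii) removes from \cite[Theorem 1.2]{FSV} the assumption that the curvature forms of the bundle are parallel. As in \cite{GJS,SW,FSV}, the proof begins by controlling the metric in the transverse directions.

\section{Proof of Theorem \ref{t:criterion}}\label{s:criterion}

\subsection{Evolution equations}

We identify the form $\sqrt{-1}\chi_{i\bar j}dz^i\wedge d\bar z^j$ with the Hermitian tensor $\chi_{i\bar j}$. Commas denote coordinate derivatives, dots denote time derivatives, and $\del\delb v$ stands for the tensor $v_{,i\bar j}$. Norms are full contractions with $g=g_t$. Formulas with repeated lower indices are written at a point where $g$ is the identity matrix. We put
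\[
\Delta=g^{p\bar q}\del_p\del_{\bar q},\qquad \square=\del_t-\Delta,\qquad \rho(h)=-\del\delb\log\det h,
\]
and normalize $c_1(M)$ to be the class of $\rho(h)$.

For a Hermitian tensor $\chi$ let $T(\chi)_{pi\bar q}=\chi_{i\bar q,p}-\chi_{p\bar q,i}$, and write $T=T(g)$ and $\theta_i=g^{p\bar q}T_{pi\bar q}$. For a $(1,0)$-form $\beta$ let
\[
(D\beta)_{i\bar j}=\beta_{i,\bar j}+\overline{\beta_{j,\bar i}},\qquad
\delta\beta=g^{p\bar q}\beta_{p,\bar q},\qquad
A(\beta)_{p\bar q}=\beta_{p,\bar q}+\beta_i\overline{T_{iq\bar p}},
\]
\begin{equation}\label{f:L}
(\cL\beta)_i=\Delta\beta_i+(\del_ig^{p\bar q})\beta_{p,\bar q}=\del_i\delta\beta+g^{p\bar q}T(D\beta)_{pi\bar q}.
\end{equation}
The tensors $D\beta$ are exactly the Aeppli-exact ones. Note that $\tr_gD\beta=2\re\delta\beta$, and that $\cL\beta=\del\delta\beta$ when $\del\beta=0$. Pluriclosed flow is the equation
\begin{equation}\label{f:flow}
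\dot g=D\theta+\del\delb\log\det g=D\zeta,\qquad \zeta:=\theta+\tfrac12\del\log\det g,
\end{equation}
where $\zeta$ is defined in a coordinate chart.

Set $\Gamma_{pik}=g_{i\bar k,p}$. If $\chi$ is pluriclosed, then $\del_{\bar j}T(\chi)_{pi\bar q}$ is symmetric in $j,q$ and skew in $p,i$. Hence
\begin{equation}\label{f:divtheta}
\delta\big(g^{p\bar q}T(\chi)_{pi\bar q}\,dz^i\big)=-\overline{\Gamma_{ipq}}\,T(\chi)_{pi\bar q}=\tfrac12\IP{T(\chi),T}.
\end{equation}
In particular $\delta\theta=\frac12|T|^2$. Tracing (\ref{f:flow}) now gives
\begin{equation}\label{f:det}
\square\log\det g=|T|^2,\qquad \delta\zeta=\tfrac12\tr_g\dot g.
\end{equation}

The first identity in the next lemma is known (cf.\ \cite[Proposition 2.4]{S26}). We include its proof because the precise form matters.

\begin{lemma}\label{l:bochner}
Let $\nabla$ be the $(1,0)$-part of the Chern connection. For any smooth family $\beta$ of local $(1,0)$-forms,
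\begin{align}
\square|\beta|^2&=-|\nabla\beta|^2-|A(\beta)|^2+2\re\IP{(\del_t-\cL)\beta,\beta}.\label{f:bochner}
\end{align}
Moreover,
\begin{align}
\big((\del_t-\cL)\zeta\big)_i&=T_{iq\bar p}\,\dot g_{p\bar q}.\label{f:zeta}
\end{align}
\end{lemma}

\begin{proof}
Expanding (\ref{f:flow}) and using the pluriclosed condition gives the familiar formula
\[
\square g_{i\bar j}=T_{ip\bar k}\overline{T_{jp\bar k}}-\Gamma_{pik}\overline{\Gamma_{pjk}}.
\]
The inverse matrix therefore satisfies $\square(g^{-1})_{ij}=-T_{ip\bar k}\overline{T_{jp\bar k}}-\overline{\Gamma_{pki}}\Gamma_{pkj}$. With $\mathfrak s=(\del_t-\cL)\beta$ we have $\square\beta_i=\mathfrak s_i-\Gamma_{iqp}\beta_{p,\bar q}$. Applying the product rule to $|\beta|^2=\bar\beta_i(g^{-1})_{ij}\beta_j$ gives
\begin{align*}
\square|\beta|^2=2\re\IP{\mathfrak s,\beta}
&-\big(|\beta_{j,p}|^2-2\re\bar\beta_i\overline{\Gamma_{pji}}\beta_{j,p}+|\Gamma_{pji}\beta_i|^2\big)\\
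&-\big(|\beta_{p,\bar q}|^2+2\re\bar\beta_iT_{iq\bar p}\beta_{p,\bar q}+|\bar\beta_iT_{iq\bar p}|^2\big),
\end{align*}
which is (\ref{f:bochner}).

Next differentiate $\zeta_i=g^{p\bar q}g_{i\bar q,p}-\frac12\del_i\log\det g$ in time, and use $\dot g=D\zeta$:
\[
\dot\zeta_i=-\Gamma_{qip}\dot g_{p\bar q}+\Delta\zeta_i+\del_i\overline{\delta\zeta}+\Gamma_{iqp}\overline{\zeta_{q,\bar p}}-\tfrac12\del_i\tr_g\dot g.
\]
The third and fifth terms cancel by (\ref{f:det}). Substituting $\overline{\zeta_{q,\bar p}}=\dot g_{p\bar q}-\zeta_{p,\bar q}$ gives (\ref{f:zeta}).
\end{proof}

\subsection{Schwarz lemma estimates}

From now on $M$ is compact and the flow is smooth on $[0,\tau)$ with $\tau<\infty$. Constants may depend on $\tau$, on the initial data and on background choices, but not on $t<\tau$.

Let $P_{s,t}$ be the solution operator of $\square v=0$ from time $s$ to time $t$. At each point it is integration against a probability measure. Define
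\[
(\cI q)(t)=\int_0^tP_{s,t}\,q(s)\,ds,\qquad\text{so that}\qquad v(t)=P_{0,t}v(0)+\cI(\square v)(t)
\]
for smooth $v$. Fix a Hermitian metric $h$, and put
\[
u=\cI(\tr_gh),\qquad U(t)=1+\sup_{M\times[0,t]}u.
\]
A bound such as $q\leq CU$ means that $q(x,t)\leq CU(t)$ for all $(x,t)$.

\begin{lemma}\label{l:schwarz}
Let $G_t$ be a smooth family of Hermitian metrics on a holomorphic vector bundle $E\to M$, such that $\square|s|^2_G\leq0$ for every local holomorphic section $s$. Let $\hat G$ be a fixed metric on $E$ whose curvature is at least $-\chi\otimes\mathrm{Id}$ in the sense of Griffiths, where $\chi$ is a real $(1,1)$-form. Then $G\leq Ce^{\cI(\tr_g\chi)}\hat G$.
\end{lemma}

\begin{proof}
Suppose $\Psi=\log(|s|_G^2/|s|^2_{\hat G})-\cI(\tr_g\chi)-\epsilon t$ attains its maximum over nonzero $s\in E$ and $t\leq t_1$ at a positive time. Extend $s$ holomorphically so that its $\hat G$-covariant derivative vanishes at the maximum point. Then $\Delta\log|s|^2_{\hat G}\leq\tr_g\chi$ there.

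Multiplying $s$ by a nonvanishing holomorphic function does not change $\square\log|s|_G^2$, and can be used to make the point critical for $|s|_G^2$. Hence $\square\log|s|^2_G\leq0$. Thus $\square\Psi\leq-\epsilon$ at the maximum, which is impossible. Now let $\epsilon\to0$.
\end{proof}

We use two published results.

\smallskip
\noindent\textbf{(A)} (\cite{GJS}.) There are a time-independent holomorphic structure on $T^{1,0}\oplus\Lambda^{1,0}$ and $(2,0)$-forms $b_t$ such that the metrics $|V+\eta|_G^2=|V|_g^2+|\eta+\iota_Vb|_g^2$ solve $G^{-1}\dot G=-S^G_g$. Here $S_g^G$ is the $g$-trace of the Chern curvature of $G$. Consequently $\square|s|_G^2=-|\nabla^Gs|^2\leq0$ for local holomorphic sections $s$.

\smallskip
\noindent\textbf{(B)} (\cite[Theorems 1.7 and 1.8]{S16}; see also \cite{JS}.) If $\tau<\tau^*$ and $g_t\geq c\,g_0$ on $[0,\tau)$ for some $c>0$, then the flow extends smoothly past $\tau$.

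\smallskip
Apply Lemma \ref{l:schwarz} to the bundle in (A), with $\chi=Ch$. Evaluating on covectors and on vectors gives
\begin{equation}\label{f:equiv}
e^{-CU}h\leq g\leq e^{CU}h.
\end{equation}
By (B), it is therefore enough to bound $U$.

\subsection{Scalar curvature with a one-form weight}

Define
\[
N=\cI(\tr_g\rho(h)),\qquad \phi=\tfrac12\Big(\log\frac{\det g}{\det h}+N\Big),\qquad \xi=\theta+\del\phi.
\]
By (\ref{f:det}) we have $\square\phi=\frac12|T|^2$, so $\phi$ is a dilaton flow in the sense of \cite{S23}. The maximum principle and (\ref{f:equiv}) give
\begin{equation}\label{f:basic}
|N|\leq C_0u,\qquad -C\leq\phi\leq CU,\qquad \cI|T|^2\leq CU.
\end{equation}

\begin{prop}\label{p:scalar}
Let $\beta$ be a smooth family of $(1,0)$-forms satisfying $\dot\beta=\del\delta\beta+\kappa\theta$ for a real constant $\kappa$. Put $\mathfrak s=(\del_t-\cL)\beta$ and
\[
\cS_\beta=\dot N-2\re\delta\beta-|\xi-\beta|^2.
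\]
Then
\[
\square\cS_\beta=|\dot g-A(\xi-\beta)|^2+|\nabla(\xi-\beta)|^2-\kappa|T|^2+2\re\IP{\mathfrak s,\xi-\beta}.
\]
\end{prop}

\begin{proof}
In a chart, the function $\ell=\log\det h-N$ satisfies $\square\ell=0$. Put $\sigma=\frac12\del\ell+\beta$ and $\eta=\zeta-\sigma=\xi-\beta$. Since $\Delta\ell=-\dot N$, we have
\[
\cS_\beta=-2\re\delta\sigma-|\eta|^2,\qquad \dot\sigma=\del\delta\sigma+\kappa\theta,\qquad(\del_t-\cL)\sigma=\mathfrak s.
\]
Differentiating $\delta\sigma$ in time and using $\delta\theta=\frac12|T|^2$ gives
\[
\square\delta\sigma=-\overline{\dot g_{p\bar q}}\,\sigma_{p,\bar q}+\tfrac\kappa2|T|^2.
\]
Now $\sigma=\zeta-\eta$, and $2\re\overline{\dot g_{p\bar q}}\,\zeta_{p,\bar q}=|\dot g|^2$ because $\dot g=D\zeta$. Hence
\[
\square(-2\re\delta\sigma)=|\dot g|^2-2\re\overline{\dot g_{p\bar q}}\,\eta_{p,\bar q}-\kappa|T|^2.
\]
On the other hand, Lemma \ref{l:bochner} gives
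\[
\square(-|\eta|^2)=|\nabla\eta|^2+|A(\eta)|^2-2\re\overline{\dot g_{p\bar q}}\,\eta_i\overline{T_{iq\bar p}}+2\re\IP{\mathfrak s,\eta}.
\]
When these are added, the two mixed terms combine to $-2\re\IP{A(\eta),\dot g}$, which completes the square.
\end{proof}

Taking $\beta=0$ recovers the scalar curvature bound of \cite{S23}:
\begin{equation}\label{f:Rlower}
\cS_0=\dot N-|\xi|^2\geq-C,\qquad\text{and hence}\qquad N\geq-C.
\end{equation}
Taking $\del\beta=0$ shows that exact forms are negligible compared with $N$. This will be the main tool for verifying (\ref{f:hyp}).

\begin{cor}\label{c:exact}
Let $\chi$ be a smooth, real, $d$-exact $(1,1)$-form. For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, pointwise on $M\times[0,\tau)$,
\[
|\cI(\tr_g\chi)|\leq\epsilon N+C_\epsilon.
\]
\end{cor}

\begin{proof}
Comparing types shows that $\chi=D\gamma$ with $\del\gamma=0$. Let $\psi=\cI(\delta\gamma)$ and $\beta=\gamma+\del\psi$. Then $\dot\psi=\delta\beta$ and $\dot\beta=\del\delta\beta=\cL\beta$. By Proposition \ref{p:scalar}, both functions $\cS_{\pm\beta/\epsilon}$ are supersolutions, so they are bounded below. Discarding the square in their definition gives $\pm2\re\dot\psi\leq\epsilon\dot N+C_\epsilon$. Integrate in time, noting that $2\re\psi=\cI(\tr_g\chi)$.
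\end{proof}

\subsection{The torsion term}

In this subsection $h$ is pluriclosed and satisfies (\ref{f:hyp}). Write $\hat T=T(h)$ and $\hat\theta_i=g^{p\bar q}\hat T_{pi\bar q}$. Then (\ref{f:hyp}), (\ref{f:divtheta}) and (\ref{f:basic}) give
\begin{equation}\label{f:hat}
\cI|\hat\theta|^2\leq CU,\qquad |\cI(\delta\hat\theta)|\leq\tfrac14\cI(|\hat T|^2+|T|^2)\leq CU.
\end{equation}
We need a similar bound for $\cI\IP{\hat\theta,\xi}$. The Cauchy--Schwarz inequality is too weak for this, so we integrate by parts against the measure $dm=e^{-\phi}dV_g$ of \cite{S23,S26}.

\begin{lemma}\label{l:measure}
For every smooth $(1,0)$-form $\gamma$ and every smooth family of real functions $v$,
\[
\int_M\delta\gamma\,dm=\int_M\IP{\gamma,\xi}\,dm,\qquad
\frac d{dt}\int_Mv\,dm=\int_M(\square v-\cS_0v)\,dm.
\]
\end{lemma}

\begin{proof}
The first identity follows from $\del_{\bar q}(g^{p\bar q}e^{-\phi}\det g)=-g^{p\bar q}\,\overline{\xi_q}\,e^{-\phi}\det g$. Applying it to $\del v$ and to $v\xi$ gives
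\[
\int_Mv\,\delta\xi\,dm=\int_M(v|\xi|^2-\Delta v)\,dm.
\]
The second identity follows, since $\del_t\log(e^{-\phi}\det g)=\dot\phi-\dot N=\delta\xi-\dot N$.
\end{proof}

\begin{prop}\label{p:torsion}
Let $q=\re\IP{\hat\theta,\xi}$. Then $\cI q\leq CU$.
\end{prop}

\begin{proof}
Write $w=\cI q$, fix $t\in(0,\tau)$, and let $U=U(t)$.

\emph{Step 1: an integral bound.} Let $v=\exp\big(w-\cI(\re\delta\hat\theta+|\hat\theta|^2)\big)$. Then
\[
\square v=v\big(q-\re\delta\hat\theta-|\hat\theta|^2-|\del\log v|^2\big).
\]
Lemma \ref{l:measure}, applied to $\gamma=v\hat\theta$, gives
\[
\int_M\square v\,dm=\int_Mv\big(\re\IP{\hat\theta,\del\log v}-|\hat\theta|^2-|\del\log v|^2\big)\,dm\leq0.
\]
By (\ref{f:Rlower}) it follows that $\frac d{dt}\int v\,dm\leq C\int v\,dm$, so $\int v\,dm\leq C$. Also $dm\geq e^{-CU}dV_h$ by (\ref{f:equiv}) and (\ref{f:basic}). Together with (\ref{f:hat}) this yields
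\begin{equation}\label{f:expint}
\int_Me^{w(t)}\,dV_h\leq e^{CU}.
\end{equation}

\emph{Step 2: a modulus of continuity.} From $\square\phi^2=\phi|T|^2-2|\del\phi|^2$ and (\ref{f:basic}) we get $\cI|\del\phi|^2\leq CU^2$, and hence $\cI|\xi|^2\leq CU^2$. By (\ref{f:equiv}) we have $|\hat\theta|^2\leq e^{CU}$. So there is a constant $C_1$ with $\cI(q^2)\leq e^{C_1U}$ on $M\times[0,t]$.

The Cauchy--Schwarz inequality gives $|w(r)|^2\leq re^{C_1U}$ for $r\leq t$. If $t\leq e^{-C_1U}$ we are done. Otherwise put $s=t-e^{-C_1U}$ and $y(r)=P_{s,r}w(s)$. Again by Cauchy--Schwarz,
\[
|w(t)-y(t)|=\Big|\int_s^tP_{r,t}\,q(r)\,dr\Big|\leq(t-s)^{1/2}\,\cI(q^2)(t)^{1/2}\leq1.
\]
Since $(\del_t-\cL)\del y=0$, formula (\ref{f:bochner}) shows that $(r-s)|\del y|^2+\frac12y^2$ is a subsolution for $r\in[s,t]$. Thus $|\del y(t)|_g\leq e^{CU}$. By (\ref{f:equiv}), the function $y(t)$ is then $e^{C_2U}$-Lipschitz with respect to $h$, for some constant $C_2$.

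\emph{Step 3: conclusion.} By Step 2, we have $w(t)\geq\max_Mw(t)-3$ on an $h$-ball of radius $e^{-C_2U}$. This ball has $h$-volume at least $e^{-CU}$. So (\ref{f:expint}) gives $\max_Mw(t)\leq CU$.
\end{proof}

\subsection{Reduction and main proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
Since $\cP$ is open, $\tau<\tau^*$. The forms $\hat g_t=h+(\tau-t)\rho(h)$ represent $[\gw_0]-tc_1(M)$ and satisfy $T(\hat g_t)=\hat T$. After moving the initial time toward $\tau$, we may assume that $\hat g_t\geq\frac12h$ on $[0,\tau]$. Choose $\beta_0$ with $g_0=\hat g_0+D\beta_0$, and define
\[
\alpha=\beta_0+\int_0^t\theta\,ds,\qquad\psi=\cI(\delta\alpha),\qquad\beta=\alpha+\del\psi,\qquad
f=\int_0^t\log\frac{\det g}{\det h}\,ds-2\re\psi.
\]
Then $\dot\psi=\delta\beta$. Integrating (\ref{f:flow}) gives a form of the reduction in \cite{S16,S26}:
\begin{equation}\label{f:reduction}
g=\hat g_t+D\beta+\del\delb f,\qquad\dot\beta=\del\delta\beta+\theta,\qquad\dot f=\log\frac{\det g}{\det h}-2\re\delta\beta.
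\end{equation}

The first equation implies $T=\hat T+T(D\beta)$. By (\ref{f:L}), the second therefore reads $(\del_t-\cL)\beta=\hat\theta$. Now (\ref{f:bochner}) gives $\square|\beta|^2\leq|\beta|^2+|\hat\theta|^2$, so by (\ref{f:hat}),
\begin{equation}\label{f:beta}
|\beta|^2\leq CU.
\end{equation}
Tracing the first equation of (\ref{f:reduction}) and using the third gives
\[
\square f=\tr_g\hat g_t+\log\frac{\det g}{\det h}-n\geq\tfrac14\tr_gh-C,
\]
where $n=\dim_{\mathbb C}M$. Hence
\begin{equation}\label{f:uf}
u\leq4f+C.
\end{equation}

Put $\lambda=8C_0$, with $C_0>0$ as in (\ref{f:basic}). Apply Proposition \ref{p:scalar} to $-\lambda\beta$, for which $\kappa=-\lambda$ and $\mathfrak s=-\lambda\hat\theta$. This gives
\[
\square\cS_{-\lambda\beta}\geq-2\lambda\re\IP{\hat\theta,\xi+\lambda\beta}\geq-2\lambda q-\lambda^2\big(|\hat\theta|^2+|\beta|^2\big).
\]
By Proposition \ref{p:torsion}, (\ref{f:hat}) and (\ref{f:beta}), it follows that $\cS_{-\lambda\beta}\geq-CU$. On the other hand, $\cS_{-\lambda\beta}\leq\dot N+2\lambda\re\delta\beta$. Using (\ref{f:reduction}) and (\ref{f:equiv}), we obtain the key estimate
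\[
\dot f\leq\lambda^{-1}\dot N+CU.
\]
Integrate this in time at a fixed point of $M$. By (\ref{f:uf}) and (\ref{f:basic}),
\[
u\leq\frac4\lambda N+C+C\int_0^tU\,ds\leq\frac12u+C+C\int_0^tU\,ds.
\]
Thus $U(t)\leq C+C\int_0^tU\,ds$, and $U$ is bounded on $[0,\tau)$ by Gr\"onwall's inequality. The theorem follows from (\ref{f:equiv}) and (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(1)]
Suppose the maximal existence time $\tau$ is less than $\tau^*$. On a compact K\"ahler manifold every class in $\cP$ contains a K\"ahler metric (\cite[Lemma 2.1]{S26}, which rests on \cite{LZ,DP}). For such a metric in $[\gw_0]-\tau c_1(M)$, the left side of (\ref{f:hyp}) vanishes. So the flow extends, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:main}(2)}

On a surface, a $(2,1)$-form is locally $dz^1\wedge dz^2$ wedged with a $(0,1)$-form. Hence for any fixed metric $h$,
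\begin{equation}\label{f:dim2}
|\del\gw_h|_g^2\leq C\,|\del\gw_h|_h^2\,\frac{\det h}{\det g}\,\tr_gh.
\end{equation}
Corollary \ref{c:volume} follows at once from this and Theorem \ref{t:criterion}. More generally, it suffices to bound the volume form from below on the support of $\del\gw_h$. We will bound it away from the exceptional curves, and then choose $h$ to be K\"ahler near them.

\subsection{Volume form estimate}

\begin{prop}\label{p:volume}
Let $\pi:M\to M_0$ be a bimeromorphic holomorphic map of compact complex manifolds, with $c_1(M_0)=0$ in $H^2(M_0,\mathbb R)$. Let $\nu$ be a smooth volume form on $M_0$, let $h$ be a Hermitian metric on $M$, and write $\pi^*\nu=e^j\,dV_h$. Then every pluriclosed flow on $M\times[0,\tau)$ with $\tau<\infty$ satisfies
\[
\frac{\det g}{\det h}\geq c\,e^{2j}\qquad\text{for some }c>0.
\]
\end{prop}

\begin{proof}
Let $\chi$ be the pullback of the Ricci form of $\nu$. It is $d$-exact by hypothesis. Away from the critical locus $E$ of $\pi$, the function $j$ is smooth and $\del\delb j=\rho(h)-\chi$. Therefore
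\[
\square\big(N+j-\cI(\tr_g\chi)\big)=0\qquad\text{on }M\setminus E.
\]
This function tends to $-\infty$ along $E$, uniformly on compact subintervals of $[0,\tau)$. By the maximum principle it is at most $\sup_Mj$.

Corollary \ref{c:exact} with $\epsilon=\frac12$ now gives $N+j\leq\frac12N+C$, that is, $N\leq C-2j$. Finally, $\log(\det g/\det h)=2\phi-N$, and $\phi\geq-C$ by (\ref{f:basic}).
\end{proof}

\subsection{Backgrounds that are K\"ahler near the exceptional curves}

\begin{lemma}\label{l:gluing}
Let $\pi:M\to M_0$ be a composition of point blow-ups of compact complex surfaces, with exceptional set $E$. Then every class in $\cP$ contains a metric that is K\"ahler in a neighborhood of $E$.
\end{lemma}

\begin{proof}
Let $g$ be a pluriclosed metric with fundamental form $\gw$. We treat each point $p\in\pi(E)$ separately. Let $B=\{|z|<1\}$ be a small coordinate ball centered at $p$, let $W=\pi^{-1}(B)$, and let $E_1,\dots,E_m$ be the components of $\pi^{-1}(p)$.

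\emph{Step 1: a local K\"ahler model.} The matrix $(E_i\cdot E_k)$ is negative definite. So there is a real divisor $Z$ supported on the $E_i$ with $Z\cdot E_k=\int_{E_k}\gw>0$ for all $k$. It is a positive combination of integral divisors having positive degree on every $E_k$. Such divisors are $\pi$-ample near $p$ (cf.\ \cite{Gra}). After shrinking $B$, we thus obtain a K\"ahler metric $g_K$ on $W$ with $\int_{E_k}\gw_K=\int_{E_k}\gw$ for all $k$.

The higher direct images of $\mathcal O_W$ and $K_W$ vanish, and $B$ is Stein. Hence $H^1(W,K_W)=H^2(W,\mathcal O)=0$. The first vanishing gives $\del\gw=\delb\eta$ for a $(2,0)$-form $\eta$. The second gives $\eta=\del a$ for a $(1,0)$-form $a$.

The form $\gw+\delb a+\del\bar a-\gw_K$ is then closed. It has zero periods on the $E_k$, which span $H_2(W,\mathbb R)$, so it is exact. Taking $(1,1)$-parts, we find a $(1,0)$-form $\gamma$ on $W$ with $g=g_K+D\gamma$.

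\emph{Step 2: gluing.} On $W\setminus E$, the function $\psi=-\log(-\log|z|^2)$ satisfies $\del\delb\psi\geq\del\psi\otimes\delb\psi$, and it tends to $-\infty$ along $E$. Fix the following:
\begin{itemize}
\item a cutoff $\eta_0$ supported in $\{|z|\leq\frac12\}$ and equal to $1$ on $\{|z|\leq\frac14\}$;
\item a smooth function $\eta_1:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$;
\item for each $L>0$, a smooth convex nondecreasing function $m_L$, with $m_L(s)=s$ for $s\geq-2L$ and $m_L$ constant for $s\leq-3L$.
\end{itemize}
Put $\eta_L=\eta_1(\psi/L)$ and
\[
h=g-D(\eta_L\gamma)+\epsilon\,\del\delb\big(\eta_0\,m_L(\psi)\big).
\]
For large $L$ this is a smooth tensor on $M$ in the Aeppli class of $g$, and it equals $g_K$ near $\pi^{-1}(p)$.

On $\{|z|\geq\frac14\}$ we have $h=g+\epsilon\,\del\delb(\eta_0\psi)$. This is positive for a small $\epsilon>0$ independent of $L$, which we now fix.

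On $\{|z|\leq\frac14\}$, the function $m_L(\psi)$ is plurisubharmonic, and it equals $\psi$ on the support of $d\eta_L$. The terms of $D(\eta_L\gamma)$ that contain $d\eta_L$ are bounded there by $\epsilon\,\del\psi\otimes\delb\psi+C\epsilon^{-1}L^{-2}\gamma\otimes\bar\gamma$. Therefore
\[
h\geq(1-\eta_L)g+\eta_Lg_K-C\epsilon^{-1}L^{-2}\,\gamma\otimes\bar\gamma,
\]
which is positive for large $L$.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorem \ref{t:main}(2)]
By case (1) we may assume that $M$ is not K\"ahler, so that $b_1(M)$ is odd. Let $\pi:M\to M_0$ be the map to the minimal model, with exceptional set $E$. By the Enriques--Kodaira classification and our hypothesis, $M_0$ is a Kodaira surface, a properly elliptic surface, or a class VII surface with $b_2=0$. In each case $c_1(M_0)^2=0$. When $b_1$ is odd, the intersection form is negative definite on real classes of type $(1,1)$ \cite[Chapter IV, \S2]{BHPV}. Hence $c_1(M_0)=0$ in $H^2(M_0,\mathbb R)$.

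Suppose the maximal existence time $\tau$ is less than $\tau^*$. By Lemma \ref{l:gluing}, the class $[\gw_0]-\tau c_1(M)$ contains a pluriclosed metric $h$ for which the support of $\del\gw_h$ is a compact subset of $M\setminus E$. On this support, $\det g/\det h$ has a positive lower bound by Proposition \ref{p:volume}. So (\ref{f:dim2}) implies (\ref{f:hyp}), and the flow extends by Theorem \ref{t:criterion}. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:foliation}}

Let $V_1,\dots,V_r$ be the holomorphic vector fields generating the action. We use local coordinates $(z^i,w^b)$ in which $V_b=\del/\del w^b$. Since $\gw^T$ is closed, it is a K\"ahler metric $g^T_{i\bar j}(z)$ in the variables $z$. Let $\rho^T$ be its Ricci form.

The expression $\det g^T\,|dz\wedge dw|^2$ defines a volume form on $M$. Hence for any Hermitian metric $h$ there is a smooth function $v$ with
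\begin{equation}\label{f:rhoT}
\rho(h)=\rho^T+\del\delb v,\qquad\text{and moreover}\qquad-C\gw^T\leq\rho^T\leq C\gw^T.
\end{equation}

\subsection{Invariant backgrounds}

\begin{lemma}\label{l:average}
Every class in $\cP$ contains a metric $h$ such that, for all Hermitian metrics $g$,
\[
|\del\gw_h|_g^2\leq C(\tr_g\gw^T)^2\,\tr_gh.
\]
\end{lemma}

\begin{proof}
Let $\gw$ be a pluriclosed metric, and let $V,V'$ be holomorphic vector fields. Cartan's formula gives
\[
L_VL_{\bar V'}\gw=\del(\iota_VL_{\bar V'}\gw)-\delb(\iota_V\iota_{\bar V'}\del\gw),
\]
which is Aeppli-exact. The orbit of $[\gw]$ therefore defines a pluriharmonic map from $\mathbb C^r$ to the finite-dimensional space $H^{1,1}_A(M,\mathbb R)$. This map is bounded, because the closure $K$ of the image of $\mathbb C^r$ in $\mathrm{Aut}(M)$ is compact. So it is constant. Averaging $\gw$ over $K$ thus produces an invariant metric $h$ in the same class.

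The coefficients of $h$ do not depend on $w$. For indices $b,c$ tangent to the orbits and arbitrary indices $p,q$, it follows that
\[
T(h)_{bc\bar q}=0,\qquad T(h)_{pb\bar c}=\del_ph_{b\bar c}.
\]
The pluriclosed condition gives $\del_{\bar q}T(h)_{pb\bar c}=\del_{\bar c}T(h)_{pb\bar q}=0$. So the global function $h_{b\bar c}=h(V_b,\bar V_c)$ is pluriharmonic, hence constant, and $T(h)_{pb\bar c}=0$.

Every term of $\del\gw_h$ therefore contains at least two factors among the $dz^i$ and $d\bar z^i$. In a finite atlas we have $|dz^i|_g^2\leq C\tr_g\gw^T$ and $|dw^b|^2_g\leq C\tr_gh$, and the claim follows.
\end{proof}

\subsection{Transverse estimate}

\begin{prop}\label{p:transverse}
Under (i) or (ii), every pluriclosed flow on $M\times[0,\tau)$ with $\tau<\infty$ satisfies $\tr_g\gw^T\leq C$.
\end{prop}

\begin{proof}
Let $E\subset\Lambda^{1,0}$ be the conormal bundle of the orbits, with the metrics $G$ and $\hat G$ induced by $g$ and $g^T$. A holomorphic one-form is annihilated by $\cL$. So by (\ref{f:bochner}), Lemma \ref{l:schwarz} applies to $E$. In case (ii) we may take $\chi=0$ there, and the proposition follows.

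In case (i) we take $\chi=C\gw^T$ and obtain
\[
\tr_g\gw^T\leq Ce^{Cu^T},\qquad u^T:=\cI(\tr_g\gw^T).
\]
It remains to bound $u^T$. For time-independent $v$, the function $\cI(\Delta v)=P_{0,t}v-v$ is bounded. So (\ref{f:rhoT}) gives $N\leq C_3(1+u^T)$ for some constant $C_3>0$.

The form $\gw^T+a\rho(h)$ is $d$-exact, so Corollary \ref{c:exact} gives
\[
u^T+aN\leq\epsilon N+C_\epsilon.
\]
Since $a\geq0$, we have $aN\geq-C$ by (\ref{f:Rlower}). Choosing $\epsilon=(2C_3)^{-1}$ yields $u^T\leq\frac12u^T+C$, as required.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorems \ref{t:foliation} and \ref{t:main}(3)]
In case (i), the semipositive form $C\gw^T-\rho^T$ represents $-(1+Ca)c_1(M)$. This holds in de Rham cohomology, and hence in Aeppli cohomology. In case (ii), the form $-\rho^T$ is semipositive and represents $-c_1(M)$. In both cases $\tau^*=\infty$.

Suppose the maximal existence time $\tau$ is finite. Choose $h\in[\gw_0]-\tau c_1(M)$ as in Lemma \ref{l:average}. Proposition \ref{p:transverse} then gives (\ref{f:hyp}), and the flow extends by Theorem \ref{t:criterion}, a contradiction. This proves Theorem \ref{t:foliation}.

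For Theorem \ref{t:main}(3), let $\mathbb C^r$ act through the structure torus, and let $\gw^T$ be the pullback of the given K\"ahler form on $B$.
\end{proof}

\end{document}
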